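# Stability and asymptotic completeness for non-self-adjoint N-body Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$-body Schrödinger operators $H$ in dimension $d\ge3$ with bounded complex short-range potentials. No sign, smallness, smoothness or spectral condition is imposed. We prove that every solution of the Schrödinger equation is asymptotically a superposition of freely moving bound clusters if and only if $e^{-itH}$ is uniformly bounded for $t\ge0$. In that case we construct the wave operators and show that they are bijective exactly when $H$ is similar to a self-adjoint operator. The proof rests on propagation along broken rays and on a Liouville theorem for bounded solutions.

## 1. Introduction

This paper concerns the scattering of several quantum particles interacting through complex potentials. In the nuclear optical model [FPW] the imaginary part of the potential is negative and accounts for absorption. In models with gain and loss, such as $\mathcal{PT}$-symmetric ones, it has no sign, and the norm of a solution of
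$$i\partial_tu=Hu\tag{1.1}$$
is neither conserved nor monotone. One would like to know whether the particles still end up as bound clusters that move freely. This property is called *asymptotic completeness*.

For real short-range potentials it was proved by Sigal and Soffer [SS], with later proofs by Graf [Gr] and Yafaev [Ya] and a long-range extension by Dereziński [De]. See [Sk] for a recent account.

For complex potentials the literature deals mainly with two particles. Kato [Ka] treated small perturbations. Simon [Si], Davies [Da], and Faupin and Fröhlich [FF] treated dissipative operators. Building on [FFr], Frantz [Fr] removed the sign condition. For relatively compact perturbations with finitely many eigenvalues and no spectral singularity, he proved that the wave operators are complete and that the evolution is bounded on the absolutely continuous subspace. For more particles, the method of Iorio and O'Carroll [IO] applies at weak coupling, where there is only one channel, and Balslev [Ba] studied complex dilations below the three-body thresholds. We know of no completeness theorem for $N\ge3$ and large potentials with both gain and loss.

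Neither group of methods applies to that case. The interaction is not relatively compact, and a non-real eigenvalue of a subsystem produces a half-line of non-real spectrum. The self-adjoint proofs use positive commutators, but the derivative of $\langle u,Bu\rangle$ now contains $\langle u,(B\operatorname{Im}V+\operatorname{Im}V\,B)u\rangle$, which has no sign and is of leading order.

We show that the only obstruction to completeness is the obvious one:

> *Either some solution of (1.1) is unbounded as $t\to+\infty$, or every solution is asymptotically a superposition of freely moving bound clusters.*

Boundedness of the evolution, which is a conclusion in [Fr], is thus the exact condition for completeness, for any number of particles. Subsystems may have infinitely many eigenvalues, embedded eigenvalues, threshold resonances and incoming spectral singularities. For real potentials we obtain a proof of the Sigal–Soffer theorem, in our class of potentials, that uses no Mourre estimate.

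*Notation.* We write $p=-i\nabla$ and $(\phi,\psi)=\int\phi\psi$. This form is **bilinear**, and $B^T$ is the corresponding transpose. The indicator function of $A$ is $1_A$, and $1_R$ is that of $\{|x|\le R\}$. Closed balls are denoted by $\bar B(y,r)$. We fix a smooth $\theta$ with values in $[0,1]$, equal to $1$ for $|y|\le\frac12$ and to $0$ for $|y|\ge1$, and set $\theta_R=\theta(x/R)$.

## 2. Abstract setting

### 2.1. The model

Let $X$ be a finite-dimensional Euclidean space. Let $\{X_a\}_{a\in\mathcal A}$ be a finite family of subspaces, closed under intersection and containing $X$ and $\{0\}$. Put $X^a=X_a^\perp$. The orthogonal projections onto $X_a$ and $X^a$ are $\pi_a$ and $\pi^a$, and we write $x_a=\pi_ax$, $x^a=\pi^ax$, $p_a=\pi_ap$. We write $b\le a$ if $X_b\supset X_a$.

On $\mathcal H=L^2(X)$ we consider
$$H=\tfrac12p^2+\sum_aV_a(x^a),\qquad\mathcal D(H)=W^{2,2}(X),$$
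with bounded measurable $V_a:X^a\to\mathbb C$, and $V_a=0$ if $X^a=\{0\}$. Then $U(t)=e^{-itH}$ is a strongly continuous group and $U(t)^T=U(t)$. We call $H$ **stable** if
$$M:=\sup_{t\ge0}\|U(t)\|<\infty.$$

For $y\in X$, let $X_y$ be the smallest $X_a$ containing $y$, and let $\pi_y$ be the orthogonal projection onto it. The set
$$Y_a=\{y:X_y\supset X_a\}=X\setminus\bigcup_{b\not\le a}X_b$$
is an open cone.

### 2.2. Subsystems and channels

The subsystem $H^a=\frac12(\pi^ap)^2+\sum_{b\le a}V_b$ acts on $L^2(X^a)$ and is of the same type as $H$. It is *proper* if $X_a\neq\{0\}$. On $\mathcal H$ we set $H_a=H^a+\frac12p_a^2$ and $I_a=H-H_a$. The groups of $H^a$ and $H_a$ are $U^a$ and $U_a$.

A **channel wave** is a function
$$\Psi(t)=e^{-it\lambda}\psi\otimes e^{-itp_a^2/2}\varphi,\qquad H^a\psi=\lambda\psi,\quad\lambda\in\mathbb R,\quad\varphi\in L^2(X_a).$$
The case $X_a=X$ gives free waves, and $X_a=\{0\}$ gives the bound states of $H$.

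**Definition 2.1.** A vector $u$ *scatters* if for every $\varepsilon>0$ there is a finite sum $\Psi$ of channel waves with $\limsup_{t\to+\infty}\|U(t)u-\Psi(t)\|<\varepsilon$. The operator $H$ is *asymptotically complete* if every $u$ scatters.

### 2.3. Spectral subspaces and energy cutoffs

Let $\sigma_{\rm b}(H)$ be the set of real eigenvalues of $H$, and $\mathcal H_{\rm b}(H)$ the closed span of their eigenvectors. The set of thresholds $\mathcal T(H)$ is the union of the sets $\sigma_{\rm b}(H^a)$ over all proper subsystems. We put
$$\mathcal K_a=\mathcal H_{\rm b}(H^a)\otimes L^2(X_a),\qquad\mathcal K=\bigoplus_a\mathcal K_a,\qquad\mathcal J(t)v=\sum_aU_a(t)v_a.$$

For $f\in C_c^\infty(\mathbb R)$ the operator $f(H)$ need not exist. When $H$ is stable we replace $U(t)f(H)$ by
$$U_f(t)=\int_0^\infty k_f(s-t)U(s)\,ds,\qquad k_f(s)=\frac1{2\pi}\int f(\lambda)e^{i\lambda s}d\lambda,\qquad t\in\mathbb R.\tag{2.1}$$
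The operators $U^a_f(t)$ and $U_{a,f}(t)$ are defined in the same way.

## 3. Assumptions and main results

### 3.1. Hypotheses

**Hypothesis 1** (Short range). There is $\delta>0$ such that $|V_a(x^a)|\le C\langle x^a\rangle^{-1-\delta}$ for all $a$.

We may and do assume $\delta\le\frac12$.

**Hypothesis 2** (Dimension). If $X_a\not\subset X_b$, then $\dim X_a-\dim(X_a\cap X_b)\ge3$.

Both hypotheses pass to subsystems. The second is used only for Cook's estimate, Lemma 4.1(ii). Remark A.1 gives a substitute in dimensions one and two.

### 3.2. Main results

Hypotheses 1 and 2 are assumed in all statements.

**Theorem 3.1.** *$H$ is asymptotically complete if and only if it is stable.*

Channel waves are bounded, so the "only if" part is the uniform boundedness principle. The content of the theorem is the converse. The next result expresses it through wave operators.

**Theorem 3.2.** *Suppose that $H$ is stable.*

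*(i) There is a unique bounded operator $\Omega:\mathcal H\to\mathcal K$ such that*
$$\lim_{t\to+\infty}\|U(t)u-\mathcal J(t)\Omega u\|=0\qquad\text{for all }u\in\mathcal H.$$
*Its range is dense, and its kernel is $\{u:U(t)u\to0\text{ as }t\to+\infty\}$.*

*(ii) The wave operator $W_-=\operatorname{s-lim}_{t\to-\infty}U(-t)\mathcal J(t)$ exists and is injective. Its range is $\{u:\sup_{t\le0}\|U(t)u\|<\infty\}$.*

*(iii) $W_-$ is surjective if and only if $H$ is similar to a self-adjoint operator. In that case $W_+=\operatorname{s-lim}_{t\to+\infty}U(-t)\mathcal J(t)$ exists and equals $\Omega^{-1}$. Both $W_\pm$ are then isomorphisms intertwining $\bigoplus_aU_a(t)|_{\mathcal K_a}$ with $U(t)$.*

We also recover the spectral facts that are usually derived from the Mourre estimate.

**Theorem 3.3.** *Suppose that $H$ is stable.*

*(i) The sets $\mathcal T(H)$ and $\mathcal T(H)\cup\sigma_{\rm b}(H)$ are closed and countable. A compact interval disjoint from $\mathcal T(H)$ contains finitely many eigenvalues, each of finite multiplicity.*

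*(ii) If a compact interval $J$ is disjoint from $\mathcal T(H)\cup\sigma_{\rm b}(H)$, there is $c>0$ such that, for every $f\in C_c^\infty(\operatorname{int}J)$,*
$$\|1_{ct}U_f(t)1_{ct}\|\le C_f\,t^{-\delta},\qquad t\ge1.$$

As in [Fr], finitely many growing modes can be allowed.

**Theorem 3.4.** *Let $\Pi$ be the Riesz projection of $H$ associated with finitely many isolated eigenvalues of finite algebraic multiplicity. Every $u\in\operatorname{Ker}\Pi$ scatters if and only if $\sup_{t\ge0}\|U(t)(1-\Pi)\|<\infty$.*

### 3.3. Applications to $N$ particles

Consider
$$H=-\sum_{j=1}^N\frac{\Delta_j}{2m_j}+\sum_{i<j}V_{ij}(x_i-x_j),\qquad x_j\in\mathbb R^d,\quad d\ge3,$$
with the centre of mass removed and $|V_{ij}(x)|\le C\langle x\rangle^{-1-\delta}$. With the metric $\sum m_j|x_j|^2$ this is the model above. All the dimensions $\dim X_a$ are multiples of $d$, so Hypothesis 2 holds.

**Corollary 3.5.** *Suppose that $\operatorname{Im}\langle u,GHu\rangle\le0$ on $\mathcal D(H)$ for some bounded, positive, boundedly invertible $G$. Then $H$ is asymptotically complete. If equality holds, then $W_\pm$ exist and are bijective.*

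Indeed, $\langle u(t),Gu(t)\rangle$ is non-increasing, or constant. The metric $G$ need not be local or compatible with the cluster structure. The case of equality covers every quasi-Hermitian $N$-body operator of the above form. It does not follow from [SS], because $G^{1/2}HG^{-1/2}$ is in general not a Schrödinger operator.

Our results do not decide whether a given $H$ is stable. By [Go] and the symmetry $H^T=H$, stability is equivalent to a condition on the resolvent: there is no spectrum in the open upper half-plane, and
$$\sup_{\sigma>0}\sigma\int\|(H-\lambda-i\sigma)^{-1}u\|^2d\lambda<\infty\quad\text{for all }u.$$

### 3.4. Organization of the paper and main ingredients

Section 4 shows that, at a large scale $L$ and up to errors $O(L^{-\delta})$, solutions propagate along broken rays. Such rays, and the compressed phase space, come from Vasy's work on self-adjoint operators [Va1, Va2], itself modelled on [MS]. Vasy uses positive commutators. We use instead that near $X_a$ the evolution is a *bounded* semigroup tensored with a free one. The energy cutoffs are handled with tools from [CT] and [HS].

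Section 5 proves Theorem 3.3 by a recursion over scales. The separation of incoming and outgoing states is in the spirit of Enss [En].

Section 6 proves Theorem 3.1. If completeness failed, duality would give a nonzero solution, bounded on all of $\mathbb R$, that is orthogonal to every channel in the remote past. We show that the fastest incoming part of such a solution must belong to a channel, so that it has no incoming part at all. Its spectrum is then countable, and it vanishes. The use of bounded complete trajectories and countable spectra follows the stability theory of semigroups [AB, LV, Vu]. The comparison with $U_a$ through a moving cutoff goes back to [DS].

## 4. Propagation along broken rays

### 4.1. Preliminary results

From now on $H$ is stable. For the sake of Theorem 3.4, we allow $H$ to contain an additional finite-rank term
$$K=K^T=\sum_j\psi_j(\psi_j',\cdot),\qquad e^{\kappa|x|}\psi_j,\ e^{\kappa|x|}\psi_j'\in L^2,\quad\kappa>0.\tag{4.1}$$
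It is counted with the potential attached to $X_a=\{0\}$, so it appears in no proper subsystem. For every compact $Z\subset Y_a$,
$$\|I_a1_{LZ}\|\le CL^{-1-\delta},\qquad L\ge1.\tag{4.2}$$

The following facts are proved in Appendix A.

**Lemma 4.1.** *(i) $\|U_a(t)\|=\|U^a(t)\|\le M$ for $t\ge0$.*

*(ii) For every channel wave, $\|U(t-s)\Psi(s)-\Psi(t)\|$ tends to $0$ as $s\to+\infty$, uniformly in $t\ge s$. It also tends to $0$ as $t\to-\infty$, uniformly in $s\le t$.*

*(iii) If $\chi$ is bounded and uniformly continuous and $v\in\mathcal K_a$ is a finite sum of products $\psi\otimes\varphi$ as in Section 2.2, then $\chi(x/t)U_a(t)v-U_a(t)\chi(p_a)v\to0$ as $t\to\pm\infty$.*

We use two standard facts about bounded semigroups on a Hilbert space; see [EN, Theorem V.2.8 and Section V.4] and [EFNS, Theorem 2.5].

**(E1)** For real $\lambda$, the strong limit $P_\lambda$ of $T^{-1}\int_0^Te^{it\lambda}U(t)dt$ exists and is a projection onto $\operatorname{Ker}(H-\lambda)$. Clearly $\|P_\lambda\|\le M$, $P_\lambda^T=P_\lambda$, and $P_\lambda P_\mu=0$ for $\lambda\ne\mu$.

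**(E2)** $\mathcal H$ is the direct sum of $\mathcal H_{\rm b}(H)$ and a closed invariant subspace $\mathcal H_{\rm s}$, and $T^{-1}\int_0^T|(\psi,U(t)\phi)|dt\to0$ for all $\phi\in\mathcal H_{\rm s}$, $\psi\in\mathcal H$.

### 4.2. Properties of the energy cutoffs

**Lemma 4.2.** *Let $f,\tilde f\in C_c^\infty(\mathbb R)$ and $s,t\ge0$.*

*(i) $U_f(t)=U_f(t)^T$ is uniformly bounded from $\mathcal H$ to $W^{2,2}$, and $(i\partial_t-H)U_f(t)=O(t^{-\infty})$.*

*(ii) $U(s)U_f(t)=U_f(s+t)+O(t^{-\infty})$ and $U_f(s)U_{\tilde f}(t)=U_{f\tilde f}(s+t)+O(\min(s,t)^{-\infty})$.*

*(iii) If $f=0$ on $\sigma_{\rm b}(H)$, there is a sequence $s_n\to\infty$ such that $\|\theta_RU_f(s_n)\theta_R\|\to0$ for every $R$.*

*Proof.* Since $k_f'=ik_{\lambda f}$, we have $i\partial_tU_f=U_{\lambda f}$ and $HU_f(t)=U_{\lambda f}(t)-ik_f(-t)$. This gives (i). For (ii), write $U_f(t)=\int_{-t}^\infty k_f(s)U(t+s)ds$ and use $k_{f\tilde f}=k_f*k_{\tilde f}$ and the rapid decay of $k_f$.

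In (iii), $U_f(t)\to0$ strongly on $\mathcal H_{\rm b}(H)$. By (E2), $|(\psi,U_f(t)\phi)|$ therefore has Cesàro limit $0$ for all $\phi,\psi$. By separability, $U_f(s_n)\to0$ weakly along some sequence. By (i) and interpolation, $\langle p\rangle U_f(s_n)\langle p\rangle$ is bounded, so it also tends weakly to $0$. Finally $\theta_R\langle p\rangle^{-1}$ is compact. ∎

Fix a compact interval $J$ and put $\mathcal F=C_c^\infty(\operatorname{int}J)$. For $f\in\mathcal F$, we denote by $f_1\in\mathcal F$ a function equal to $1$ near $\operatorname{supp}f$. On the fibre $p_a=\xi$,
$$U_{a,f}(t)=e^{-it\xi^2/2}\,U^a_{f(\cdot+\xi^2/2)}(t).\tag{4.3}$$

**Lemma 4.3.** *There is $\Lambda\ge1$ such that the following hold for all $f\in\mathcal F$ and all $a$, including the case $H_a=H$.*

*(i) If $t\in\mathbb R$ and $D=\operatorname{dist}(A,B)\ge\Lambda t$, then $\|1_AU_{a,f}(t)1_B\|\le C_n\langle D-\Lambda t\rangle^{-n}$ for all $n$.*

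*(ii) $U_{a,f}(t)1_{\{|p_a|\ge\Lambda\}}=O(t^{-\infty})$ as $t\to+\infty$.*

*(iii) Let $\chi\in C_c^\infty(X)$ and $h>0$ be such that the closed $\Lambda h$-neighbourhood of $\operatorname{supp}\chi$ lies in $Y_a$. Then*
$$\big(U_f(hL)-U_{a,f}(hL)\big)\chi(x/L)=O(L^{-\delta}),$$
*and the same holds with $\chi(x/L)$ on the left.*

*Proof.* (i) By Lemma 4.1(i) it suffices to treat $H$. Let $\mathcal R(z)=(H-z)^{-1}$, where $\operatorname{Re}z\in J$ and $\sigma=\operatorname{Im}z\in(0,1]$. Stability gives $\|\mathcal R(z)\|\le M/\sigma$, and hence $\|\nabla\mathcal R(z)\|\le C/\sigma$.

Let $\rho$ be a mollification at unit scale of $\min(\operatorname{dist}(x,B),D)$, and let $\beta=\sigma/\Lambda$. Then
$$e^{\beta\rho}He^{-\beta\rho}-H=\beta\nabla\rho\cdot\nabla+O(\beta).$$
For $\Lambda$ large, the product of this operator with $\mathcal R(z)$ has norm at most $\frac12$. Therefore $\|1_A\mathcal R(z)1_B\|\le C\sigma^{-1}e^{-\sigma D/\Lambda}$.

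Let $F$ be an almost analytic extension of $f$ supported in $J+i[-1,1]$. By (2.1) and Stokes' formula,
$$U_f(t)=\lim_{\sigma\downarrow0}\frac1{2\pi i}\int f(\lambda)e^{-it\lambda}\mathcal R(\lambda+i\sigma)d\lambda=\frac1\pi\int_{\operatorname{Im}z>0}\bar\partial F(z)e^{-itz}\mathcal R(z)\,d^2z.\tag{4.4}$$
Thus $\|1_AU_f(t)1_B\|\le C_n\int_0^1\sigma^{n-1}e^{-\sigma(D/\Lambda-t)}d\sigma$, which proves (i).

(ii) The real part of $H^a$ is bounded below by a constant $-E$. Enlarge $\Lambda$ so that $\Lambda^2/2\ge\sup J+E+1$. For $|\xi|\ge\Lambda$, the function $f(\cdot+\xi^2/2)$ is supported in $(-\infty,-E-1]$, where the resolvent of $H^a$ is analytic with norm at most $1$. Use (4.3) and integrate by parts in the first integral of (4.4).

(iii) Duhamel's formula and (2.1) give
$$U_f(t)-U_{a,f}(t)=-i\int_0^\infty U(s)I_aU_{a,f}(t-s)\,ds.$$
Choose a compact $Z\subset Y_a$ and $\varepsilon>0$ with $\operatorname{dist}(\operatorname{supp}\chi,X\setminus Z)\ge\Lambda h+\varepsilon$. Insert $1_{LZ}+1_{X\setminus LZ}$ to the right of $I_a$. By (4.2), the first term contributes at most
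$$CL^{-1-\delta}\int_{-\infty}^{hL}\|U_{a,f}(t)\|dt\le CL^{-\delta}.$$
By (i), the second contributes at most $C_n\int_0^\infty\langle\varepsilon L+\Lambda s\rangle^{-n}ds$. The last assertion follows by transposition. ∎

### 4.3. The wave front set

A **family** is a bounded collection of vectors $\phi_i\in\mathcal H$, each with a scale $L_i$, where $\inf L_i>0$. The index set is arbitrary, and we omit the index. A family of vectors or operators is **negligible** if its norm is at most $CL^{-\delta}$. We write $\approx$ for equality up to a negligible family. Since the index may include an arbitrary unit vector, statements about families give estimates in operator norm.

Let $\mathcal S$ be the unital algebra of functions on $X\times X$ generated by
$$\chi(y)g(\pi_a\xi),\qquad\chi\in C_c^\infty(Y_a),\quad g\in\mathbb C+C_c^\infty(X_a).$$
It contains all $\chi(y)$ with $\chi\in C_c^\infty(X)$. Put $q^L=q(x/L,p)$. We have $\|[\chi(x/L),g(p_a)]\|\le C/L$. So, up to $O(L^{-1})$, the map $q\mapsto q^L$ is multiplicative, and the transpose of $q^L$ has symbol $q(y,-\xi)$.

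For $y'$ near $y$, a symbol $q(y',\xi)$ in $\mathcal S$ depends on $\xi$ only through $\pi_y\xi$. A *bump* at $(y,\xi)$ is a symbol $\chi(y')g(\pi_y\xi')$, where $\chi$ and $g$ are supported in small balls around $y$ and $\pi_y\xi$ and equal $1$ near these points. If $q=1$ near $(y,\xi)$, then $qq'=q'$ for all sufficiently small bumps $q'$ at $(y,\xi)$.

**Definition 4.4.** Let $\Sigma=X\times\bar B(0,\Lambda)$. A point of $\Sigma$ lies outside $\mathrm{WF}(\phi)$ if $q^L\phi\approx0$ for some $q\in\mathcal S$ equal to $1$ near that point. Equivalently, this holds for all sufficiently small bumps at the point.

We shall use three elementary properties.

* The set $\mathrm{WF}(\phi)\subset\Sigma$ is closed, and it contains $(y,\xi)\in\Sigma$ if and only if it contains $(y,\pi_y\xi)$.
* $\mathrm{WF}(\phi+\psi)\subset\mathrm{WF}(\phi)\cup\mathrm{WF}(\psi)$ and $\mathrm{WF}(q^L\phi)\subset\mathrm{WF}(\phi)\cap\operatorname{supp}q$.
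* Replace the scales $L_i$ by $\sigma_iL_i$, with $\sigma_i$ in a compact set $S\subset(0,\infty)$. Then the new wave front set is contained in $\{(y/\sigma,\xi):\sigma\in S,\ (y,\xi)\in\mathrm{WF}(\phi)\}$.

For the last property, suppose that no point $(\sigma y,\xi)$, $\sigma\in S$, is in $\mathrm{WF}(\phi)$. Cover these points by finitely many bumps with negligible action on $\phi$. Each dilate of a small enough bump at $(y,\xi)$ is then supported where one of them equals $1$.

**Lemma 4.5.** *Let $f\in\mathcal F$, let $t=t_i\ge hL_i$ for some fixed $h>0$, and put $u=U_f(t)\phi$. Let $q\in\mathcal S$ have compact support in $y$.*

*(i) If $\operatorname{supp}q\cap\mathrm{WF}(\phi)=\emptyset$, then $U_f(t)q^L\phi\approx0$.*

*(ii) If $\operatorname{supp}q\cap\mathrm{WF}(u)=\emptyset$, then $q^Lu\approx0$.*

*(iii) Let $\psi$ be a family and $\chi\in C_c^\infty(X)$. Suppose that $(y,-\xi)\notin\mathrm{WF}(\psi)$ whenever $(y,\xi)\in\mathrm{WF}(u)$ and $y\in\operatorname{supp}\chi$. Then $(\psi,\chi(x/L)u)=O(L^{-\delta})$.*

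*Proof.* We first show that
$$U_f(t)q^L\approx0\approx q^LU_f(t)\qquad\text{if }\operatorname{supp}q\cap\Sigma=\emptyset.\tag{4.5}$$
Near each $y$, such a symbol vanishes for $|\pi_y\xi|<\Lambda+\varepsilon$, with some $\varepsilon>0$. By a partition of unity, $q$ is a finite sum of terms $\chi(y)(1-g(\pi_a\xi))q$, where $\chi\in C_c^\infty(Y_a)$ and $g=1$ on $\{|\xi_a|\le\Lambda\}$. For small $h'>0$, Lemmas 4.2(ii) and 4.3 give
$$U_f(t)\chi(x/L)(1-g(p_a))\approx U(t-h'L)U_{a,f}(h'L)(1-g(p_a))\chi(x/L)\approx0.$$
This and its transpose prove (4.5).

For (i), choose finitely many $q_j$ with $q_j^L\phi\approx0$ such that the interiors of the sets $\{q_j=1\}$ cover $\operatorname{supp}q\cap\Sigma$. Put $q'=q\prod_j(1-q_j)$. Then $q^L\phi\approx q'^L\phi$, and (4.5) applies to $q'$. The proof of (ii) is the same.

For (iii), cover $\operatorname{supp}\chi\times\bar B(0,\Lambda)$ in this way, with either $q_j^Lu\approx0$ or $(q_j^L)^T\psi\approx0$ for each $j$. Write
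$$\chi=\sum_j\chi q_j\prod_{i<j}(1-q_i)+\chi\prod_j(1-q_j),$$
and apply (4.5) to the last term. ∎

### 4.4. The propagation theorem

**Lemma 4.6.** *Let $f\in\mathcal F$, $h>0$ and $(y_0,\xi_0)\in\mathrm{WF}(U_f(hL)\phi)$. Suppose that $\bar B(y_0,\Lambda h)\subset Y_a$. Then $\mathrm{WF}(\phi)$ meets*
$$Z=\{(y,\xi)\in\Sigma:\ |y-y_0|\le\Lambda h,\ \ \pi_ay=\pi_a(y_0-h\xi_0),\ \ \pi_a\xi=\pi_a\xi_0\}.$$

*Proof.* Let $q=\chi(y)g(\pi_a\xi)$ equal $1$ near $(y_0,\xi_0)$, with $\chi$ and $g$ supported within $\varepsilon$ of $y_0$ and $\pi_a\xi_0$. Let $q'=\chi_1(y)\chi_2(\pi_ay)g_1(\pi_a\xi)$, where

* $\chi_1=1$ on $\bar B(y_0,\Lambda h+2\varepsilon)$,
* $\chi_2=1$ within $(2+h)\varepsilon$ of $\pi_a(y_0-h\xi_0)$,
* $g_1=1$ on $\operatorname{supp}g$,

and each factor is supported within a further $\varepsilon$. For small $\varepsilon$ both symbols are in $\mathcal S$. We claim that
$$q^LU_{a,f}(hL)\approx q^LU_{a,f}(hL)q'^L.$$

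The factor $g_1(p_a)$ can be inserted because $p_a$ commutes with $U_a$. The factor $\chi_1$ can be inserted by Lemma 4.3(i). For $\chi_2$, restrict (2.1) to $|s-hL|\le L^{1/2}$, at a cost $O(L^{-\infty})$, and write $U_a(s)=U^a(s)\otimes e^{-isp_a^2/2}$. By non-stationary phase, the convolution kernel of $g(p_a)e^{-isp_a^2/2}$ has $L^1$ norm $O(L^{-\infty})$ outside the $\varepsilon L/2$-neighbourhood of $s\operatorname{supp}g$. This proves the claim.

By Lemma 4.3(iii) we deduce $q^LU_f(hL)\approx q^LU_f(hL)q'^L$. If $Z$ does not meet $\mathrm{WF}(\phi)$, then neither does $\operatorname{supp}q'$ for small $\varepsilon$. Lemma 4.5(i) then gives $q^LU_f(hL)\phi\approx0$, a contradiction. ∎

A **ray** is a $\Lambda$-Lipschitz curve $y(\tau)$ in $X$ such that, for each $a$, $\pi_ay$ is affine on every interval on which $y$ stays in $Y_a$. Its **momentum** $\xi(\tau)\in X_{y(\tau)}$ is the derivative of $\tau'\mapsto\pi_{y(\tau)}y(\tau')$ at $\tau'=\tau$. Two rays can be concatenated if their positions and momenta agree at the junction.

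**Lemma 4.7.** *Along a ray, $|y|$ is convex, with derivative $y\cdot\xi/|y|$ where $y\ne0$. Moreover $s=y\cdot\xi$ satisfies*
$$s(\tau_2)-s(\tau_1)\ge\frac{|y(\tau_2)-y(\tau_1)|^2}{\tau_2-\tau_1},\qquad\tau_1<\tau_2.\tag{4.6}$$

*Proof.* Fix $\tau$ and let $X_a=X_{y(\tau)}$. For $\tau'$ near $\tau$ we have $\pi_a\xi(\tau')=\xi(\tau)$, so
$$s(\tau')-s(\tau)=(\tau'-\tau)|\xi(\tau)|^2+\pi^ay(\tau')\cdot\xi(\tau').$$
Since $|\pi^ay(\tau')|\le\Lambda|\tau'-\tau|$, the Dini derivatives of $s$ are everywhere bounded by $2\Lambda^2$. Hence $s$ is Lipschitz.

For each $a$, the derivative of $\pi^ay$ vanishes almost everywhere on $\{\pi^ay=0\}$. So $\dot y=\xi$ and $\dot s=|\dot y|^2$ almost everywhere, and $(|y|^2/2)'=s$ everywhere. The Cauchy–Schwarz inequality gives (4.6). It also shows that $(|y|^2+\varepsilon)^{1/2}$ has nonnegative second derivative for every $\varepsilon>0$. ∎

**Theorem 4.8.** *Let $f\in\mathcal F$, $\tau>0$ and $(y,\xi)\in\mathrm{WF}(U_f(\tau L)\phi)$. There is a ray on $[0,\tau]$ with $(y(\tau),\xi(\tau))=(y,\pi_y\xi)$ and $(y(0),\xi(0))\in\mathrm{WF}(\phi)$.*

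*Proof.* Let $h=\tau/n$. For $k\ge2$ we have $U_f(khL)\approx U_{f_1}(hL)U_f((k-1)hL)$. Starting from $(y_n,\xi_n)=(y,\xi)$, apply Lemma 4.6 $n$ times. At the point $y_k$ use the subspace $X_a=\bigcap_{y'\in\bar B(y_k,\Lambda h)}X_{y'}$.

We obtain points $(y_k,\xi_k)\in\Sigma$ with $(y_0,\xi_0)\in\mathrm{WF}(\phi)$ and $|y_k-y_{k-1}|\le\Lambda h$. They satisfy
$$\pi_b\xi_{k-1}=\pi_b\xi_k=h^{-1}\pi_b(y_k-y_{k-1})\qquad\text{whenever }\bar B(y_k,\Lambda h)\subset Y_b.\tag{4.7}$$
Let $n\to\infty$ along a subsequence for which the polygons through the $y_k$ converge uniformly and the initial momenta $\xi_0$ converge.

If the limit curve stays in $Y_b$ on a compact interval, then for large $n$ (4.7) applies to all steps meeting that interval. So the limit is a ray. Its final momentum is $\pi_y\xi$, and its initial momentum is $\pi_{y(0)}\lim\xi_0$. We conclude because $\mathrm{WF}(\phi)$ is closed. ∎

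**Remark 4.9.** Sections 4.3 and 4.4 do not use that $\{0\}$ belongs to the family of subspaces. They therefore apply to $H_a$ with the family $\{X_b\}_{b\le a}$. Along the corresponding rays, $\pi_ay$ is affine throughout. Over the original cone $Y_a$, the two families have the same bumps and define the same wave front set.

## 5. Estimates away from the thresholds

We prove Theorems 3.1 and 3.3 together, by induction on $\dim X$. If $X=\{0\}$, then $H=0$ and $U_f(t)=f(0)+O(t^{-\infty})$, so both hold.

Assume that they hold in lower dimensions. By Lemma 4.1(i) they apply to all proper subsystems. In particular $\mathcal T(H)$ is closed and countable. In this section, $J$ is disjoint from $\mathcal T(H)$.

### 5.1. Absence of slow rays

**Lemma 5.1.** *There is $\varepsilon\in(0,\frac1{32}]$, depending only on $H$ and $J$, with the following property. Suppose that $f\in\mathcal F$ and*
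$$(y,\xi)\in\mathrm{WF}(U_f(\tau L)\phi),\qquad0<|y|\le\tau/2,\qquad y\cdot\xi\le\varepsilon|y|.$$
*Then there is $(y',\xi')\in\mathrm{WF}(\phi)$ with $y'\cdot\xi'\le0$ and $\varepsilon\tau\le|y'|\le2\Lambda\tau$.*

*Proof.* Apply Theorem 3.3(ii) to the proper subsystems, on an interval slightly larger than $J$. By the Banach–Steinhaus theorem, its constants are uniform over bounded sets of test functions. By (4.3), there is $c\in(0,1]$ such that, for $X_a\ne\{0\}$ and $f\in\mathcal F$,
$$\big\|1_{\{|x^a|\le2ct\}}1_{\{|p_a|\le2c\}}U_{a,f}(t)1_{\{|x^a|\le2ct\}}\big\|\le Ct^{-\delta}.\tag{5.1}$$

For each unit vector $e$, let $X_a=X_e$ and choose $h_e\in(0,1]$ with $\bar B(e,2\Lambda h_e)\subset Y_a$. Cover the unit sphere by finitely many of the open balls with centre $e$ and radius $ch_e/2$. Let $h_*$ be the smallest of the corresponding $h_e$, and put $\varepsilon=c^2h_*/(32\Lambda)$.

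After a change of scale we may assume $|y|=1$ and $\tau\ge2$. Let $a$ and $h=h_e$ belong to a ball containing $y$. Then $|\pi^ay|<ch/2$ and $\bar B(y,\Lambda h)\subset Y_a$. Put $\psi=U_f((\tau-h)L)\phi$, so that $(y,\xi)\in\mathrm{WF}(U_{f_1}(hL)\psi)$. We claim that some ray on $[\tau-h,\tau]$ joins $\mathrm{WF}(\psi)$ to $(y,\pi_y\xi)$ and satisfies
$$|y(\tau)-y(\tau-h)|\ge ch/2.\tag{5.2}$$

If $|\pi_a\xi|\ge c$, any ray given by Theorem 4.8 will do, since $\pi_ay(\cdot)$ is affine.

Suppose $|\pi_a\xi|<c$. Choose $\zeta\in C_c^\infty(X)$ supported in $\{|\pi^ay'|<2ch\}$ and equal to $1$ near $\{|\pi^ay'|\le ch\}\cap\bar B(y,\Lambda h)$. By Lemma 4.3(iii) and (5.1), $(y,\xi)$ is not in the wave front set of $U_{f_1}(hL)\zeta(x/L)\psi$. Hence it is in that of $U_{f_1}(hL)(1-\zeta(x/L))\psi$. Theorem 4.8 gives a ray starting in $\mathrm{WF}(\psi)$ with $|\pi^ay(\tau-h)|>ch$. This proves the claim.

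By (4.6) and (5.2), $s(\tau-h)\le\varepsilon-c^2h/4\le-c^2h_*/8$. As $|y(\tau-h)|\le2\Lambda$, the derivative of $|y(\cdot)|$ at $\tau-h$ is at most $-2\varepsilon$. Extend the ray to $[0,\tau]$ by Theorem 4.8, so that it starts in $\mathrm{WF}(\phi)$. Lemma 4.7 gives $s(0)\le0$ and $|y(0)|\ge2\varepsilon(\tau-h)\ge\varepsilon\tau$. Finally $|y(0)|\le1+\Lambda\tau\le2\Lambda\tau$. ∎

### 5.2. Localized data are outgoing at all scales

Put $c_0=\varepsilon/4$. We call a bounded set of vectors **non-incoming** if the family obtained by giving each of them every scale $L\ge1$ has no wave front point with $y\cdot\xi<0$.

**Proposition 5.2.** *Let $f\in\mathcal F$. Consider the family $U_f(T)1_{c_0T}\phi$, indexed by $T\ge1$, $\|\phi\|\le1$ and $L\ge1$. It has no wave front point with $y\ne0$ and $y\cdot\xi\le0$. Moreover, for $\psi$ in a non-incoming set and $R,T\ge1$,*
$$\big|\big(\psi,(1-\theta_R)U_f(T)1_{c_0T}\phi\big)\big|\le CR^{-\delta}\|\phi\|.\tag{5.3}$$

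*Proof.* Let
$$\Gamma=\{(y,\xi)\in\Sigma:\varepsilon\le|y|\le2\Lambda,\ y\cdot\xi\le0\},\qquad\mathcal C=\{(y,\xi)\in\Sigma:y\neq0,\ y\cdot\xi\le\varepsilon|y|\}.$$
Take $q=1-\prod(1-q_j)$, where the $q_j$ are finitely many small bumps covering $\Gamma$. We can arrange that $q=1$ near $\Gamma$, that $q$ is supported in $\{\varepsilon/2\le|y|\le3\Lambda\}$, and that $\operatorname{supp}q\cap\Sigma\subset\mathcal C$. For $\|\phi\|\le1$ put
$$E(t,L)=\|q^LU_f(t)1_{c_0T}\phi\|.$$
The wave front set of our family is invariant under dilations of $y$. So the first assertion follows once we prove $E(T,L)\le CL^{-\delta}$.

*Large scales.* Give $U_f(t)1_{c_0T}\phi$, for $T/2\le t\le T$, the scale $t$. The initial data then have wave front set in $\{|y|\le\varepsilon/2\}$. Suppose that the evolved family has a wave front point $(y,\xi)\in\mathcal C$. If $|y|\le\frac12$, Lemma 5.1 gives an initial point with $|y'|\ge\varepsilon$. If $|y|>\frac12$, Theorem 4.8 and convexity give $|y(0)|\ge|y|-\varepsilon>\varepsilon$. Both are impossible.

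By rescaling and Lemma 4.5(ii), $E(t,L)\le CL^{-\delta}$ when $L/t$ lies in a compact subset of $(0,\infty)$. For large $L/t$ the same bound follows from Lemma 4.3(i). So for every $\tau\ge1$,
$$E(t,L)\le C_\tau L^{-\delta}\qquad\text{if }T/2\le t\le T,\quad L\ge T/(4\tau).\tag{5.4}$$

*Recursion.* Let $\tau\ge6\Lambda$. At scale $L$, the wave front set of a family $(1-q^{\tau L})\phi'$ avoids $\{(\tau y,\xi):(y,\xi)\in\Gamma\}$. Lemmas 5.1 and 4.5(ii) therefore give
$$\|q^LU_{f_1}(\tau L)(1-q^{\tau L})\|\le C_\tau L^{-\delta}.$$
Together with Lemma 4.2(ii), this yields
$$E(t,L)\le C_0E(t-\tau L,\tau L)+C_\tau L^{-\delta},\qquad t\ge2\tau L.$$
Here $C_0=\sup_L\|q^L\|\sup_t\|U_{f_1}(t)\|$ does not depend on $\tau$. Fix $\tau$ so large that $C_0\tau^{-\delta}\le\frac12$.

For $L\le T/4$, put $L_k=\tau^kL$ and $t_k=T-L_1-\dots-L_k$. Let $n$ be the largest integer with $L_n\le T/4$. Then $t_k\ge T/2$ for $k\le n$, and iteration gives
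$$L^\delta E(T,L)\le2^{-n}L_n^\delta E(t_n,L_n)+2C_\tau.$$
The right side is bounded by (5.4). The case $L>T/4$ is contained in (5.4).

To prove (5.3), write $1-\theta_R=\sum_{k\ge0}\chi(x/(2^kR))$ with $\chi(y)=\theta(y/2)-\theta(y)$. The term with $L=2^kR$ is $O(L^{-\delta})$. This follows from Lemma 4.3(i) if $L\ge AT$, for a large constant $A$, and from Lemma 4.5(iii) otherwise. Now sum over $k$. ∎

The vectors $U_{\tilde f}(s)1_{c_0s}\phi'$, with $s\geq1$ and $\|\phi'\|\le1$, form a non-incoming set by the first assertion. Hence, for $f,\tilde f\in\mathcal F$ and $s,t,R\ge1$,
$$\|1_{c_0s}U_{\tilde f}(s)(1-\theta_R)U_f(t)1_{c_0t}\|\le CR^{-\delta}.\tag{5.5}$$

### 5.3. Proof of Theorem 3.3

(i) Let $J'\subset\operatorname{int}J$ be a compact interval and let $f\in\mathcal F$ equal $1$ on $J'$. If $H\psi=\lambda\psi$ with $\lambda\in J'$, then $e^{it\lambda}U_f(t)1_{c_0t}\psi\to\psi$. So (5.5) gives
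$$|(\psi',(1-\theta_R)\psi)|\le CR^{-\delta}\|\psi\|\|\psi'\|,\qquad\psi,\psi'\in\operatorname{Ker}(H-\lambda),\tag{5.6}$$
uniformly in $\lambda\in J'$.

Suppose that the total multiplicity in $J'$ is infinite. Then there are unit eigenvectors $\psi_n\rightharpoonup0$ with eigenvalues $\lambda_n\in J'$. This is clear if one eigenspace is infinite-dimensional. Otherwise choose $\lambda_n\to\lambda$ with $\lambda_n\ne\lambda$. Any weak limit point $\psi$ satisfies $\psi=P_\lambda\psi=0$, because $P_\lambda\psi_n=0$.

The $\psi_n$ are bounded in $W^{2,2}$, so $\theta_R\psi_n\to0$ in norm. The vectors $\psi_n'=P_{\lambda_n}\overline{\psi_n}$ satisfy $\|\psi_n'\|\le M$ and $(\psi_n',\psi_n)=1$. Thus (5.6) gives $1\le CMR^{-\delta}$ for all $R$, which is absurd. As $\mathcal T(H)$ is closed and countable, (i) follows.

(ii) Now let $J$ also be disjoint from $\sigma_{\rm b}(H)$. Let $s,t\ge1$, $\rho\le c_0t$ and $1\le R\le c_0s$. By Lemma 4.2(ii) and two applications of (5.5), we may insert $\theta_R$ on both sides of the middle factor of $U_{f_1}(t)U_f(s)U_{f_1}(t)$. This gives
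$$\|1_\rho U_f(2t+s)1_\rho\|\le\|1_\rho U_{f_1}(t)1_R\|^2\,\|\theta_RU_f(s)\theta_R\|+CR^{-\delta}+C\min(s,t)^{-1}.\tag{5.7}$$

Put $b_f(t,c)=\|1_{ct}U_f(t)1_{ct}\|$. In (5.7), take $\rho=c_0t$ and $s=s_n$ from Lemma 4.2(iii). Let $t\to\infty$, then $n\to\infty$, then $R\to\infty$. We obtain $b_f(t,c_0/3)\to0$ for every $f\in\mathcal F$.

Next take $c=c_0/9$, $s=t$, $R=ct$ and $\rho=3ct$. For large $t$,
$$b_f(3t,c)\le b_{f_1}(t,c_0/3)^2\,b_f(t,c)+Ct^{-\delta}.$$
So $B(t)=t^\delta b_f(t,c)$ satisfies $B(3t)\le\frac12B(t)+C$ for large $t$. Hence $B$ is bounded. ∎

## 6. Asymptotic completeness

### 6.1. A Liouville theorem

We call $w(t)=U(t)w(0)$, $t\in\mathbb R$, **channel-free** if $\sup_{t\in\mathbb R}\|w(t)\|<\infty$ and
$$\lim_{t\to+\infty}(w(-t),\Psi(t))=0\qquad\text{for every channel wave }\Psi.$$
For such $w$ put $w_f(t)=\int k_f(s)w(t+s)ds$. This solution is again channel-free, by dominated convergence. We have $(w_f)_{\tilde f}=w_{f\tilde f}$ and $Hw_f=w_{\lambda f}$, and, uniformly in $t$,
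$$w_f(t)=U_f(s)w(t-s)+O(s^{-\infty}).\tag{6.1}$$

The next proposition is the main step. It uses the asymptotic completeness of the proper subsystems, which holds by induction.

**Proposition 6.1.** *If $w$ is channel-free and $w=w_f$ for some $f\in\mathcal F$, then the set $\{w(t):t\in\mathbb R\}$ is non-incoming.*

*Proof.* Let $\mathcal W$ be the wave front set of the family $w(t)$, indexed by $t\in\mathbb R$ and $L\ge1$. It is invariant under dilations of $y$. By (6.1) and Theorem 4.8, for each $\tau>0$, every point of $\mathcal W$ is the end of a ray on $[0,\tau]$ that starts in $\mathcal W$.

*Step 1: derivatives of $w$.* Over $y\ne0$, the wave front set of $\partial_jw$ is contained in $\mathcal W$. Indeed, let $q=\chi(y)g(\pi_a\xi)$ be a bump away from $y=0$ such that $z(t)=q^Lw(t)$ is negligible. Then
$$q^LHw(t)=\int k_{\lambda f}(s)z(t+s)ds\approx0.$$
By (4.2), and since $w$ is bounded in $W^{2,2}$, we have $q^LHw=H_az+O(L^{-1})$. So $\Delta z\approx0$, and hence $q^L\partial_jw\approx\partial_jz\approx0$.

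*Step 2: the fastest incoming point.* Suppose that the proposition is false. By compactness,
$$r=\max\{-y\cdot\xi:(y,\xi)\in\mathcal W,\ |y|=1\}>0$$
is attained at some $(e,\xi)$ with $\xi\in X_e$. Let $X_a=X_e$, which is not $\{0\}$. Fix $h>0$ with $\bar B(e,2\Lambda h)\subset Y_a$.

Take a ray on $[0,h]$ from $\mathcal W$ to $(e,\xi)$. Then $\pi_ay(0)=e-h\xi$. If $\xi\ne-re$, then $|y(0)|\ge|e-h\xi|>1+hr$. By convexity, the derivative of $|y(\cdot)|$ at $0$ is then smaller than $-r$, contrary to the definition of $r$. Therefore
$$(e,-re)\in\mathcal W.\tag{6.2}$$

We shall contradict (6.2). Let $Q=g(p_a)\chi(x/L)$, where $\chi$ and $g$ are supported within $\eta$ of $e$ and $re$ and equal $1$ near these points. It suffices to prove, for some small $\eta>0$, that
$$|(w(t_0),Q\phi)|\le CL^{-\delta},\qquad t_0\in\mathbb R,\quad\|\phi\|\le1.\tag{6.3}$$
Indeed, $Q^T$ is the quantization of a bump at $(e,-re)$. All constants below are independent of $t_0$, and we write the proof for $t_0=0$.

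*Step 3: comparison with $H_a$.* The segment $S=\{\sigma e:r\le\sigma\le r+1/h\}$ and the ball $\bar B(e/h,2\Lambda)$ lie in $Y_a$. Choose $\vartheta\in C_c^\infty(Y_a)$ and $\rho>0$ such that $\vartheta=1$ on that ball and on the open $2\rho$-neighbourhood of $S$. For $t\ge hL$ put
$$v(t)=U_{a,f}(t)Q\phi,\qquad m(t)=\big(w(-t),\vartheta(x/t)v(t)\big).$$
For small $\eta$, (6.1) and parts (i) and (iii) of Lemma 4.3 give
$$(w(0),Q\phi)=m(hL)+O(L^{-\delta}).\tag{6.4}$$
Differentiating, and using $H^T=H$, Lemma 4.2(i) and (4.2), we find
$$m'(t)=\frac1t\sum_j\Big(\big(i\partial_j-\tfrac{x_j}t\big)w(-t),\ (\partial_j\vartheta)(x/t)\,v(t)\Big)+O(t^{-1-\delta}).\tag{6.5}$$

*Step 4: what leaves the cutoff is too fast.* Regard $v(t)$ as a family indexed by $(\phi,L,t)$, *with scale $t$*, and use Remark 4.9. At that scale, every wave front point $(y_0,\xi_0)$ of $Q\phi$ satisfies
$$|\pi_a\xi_0-re|\le\eta,\qquad|y_0-\sigma e|\le\eta/h\quad\text{for some }\sigma\in[0,1/h].$$
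Let $(y,\xi)\in\mathrm{WF}(v)$ with $y\in\operatorname{supp}\nabla\vartheta$. It is the end of a ray for $H_a$ on $[0,1]$ that starts at such a point. Since the $X_a$-component of this ray is affine,
$$|\pi_ay-(\sigma+r)e|\le\eta':=\eta(1+1/h).$$
If $\eta'\le\rho$, the choice of $\vartheta$ forces $|\pi^ay|\ge\rho$. By convexity,
$$\frac{y\cdot\xi}{|y|}\ge|y|-|y_0|\ge\sqrt{(\sigma+r)^2+\rho^2}-\sigma-2\eta'>r,$$
provided that $\eta$ is small enough, uniformly in $\sigma\in[0,1/h]$. By the definition of $r$, it follows that $(y,-\xi)\notin\mathcal W$.

Step 1 and Lemma 4.5(iii) now show that the sum in (6.5) is $O(t^{-\delta})$. Hence
$$|m'(t)|\le Ct^{-1-\delta},\qquad\text{uniformly in }\phi\text{ and }L.\tag{6.6}$$

*Step 5: what stays inside belongs to the channels.* Fix $\phi$ and $L$. For large $T$ and all $t\ge T$, the vector $v(t)$ is within $O(T^{-\infty})$ of $U_a(t)\phi_T$, where $\phi_T=U_a(-T)v(T)$.

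Approximate $\phi_T$ by finite sums of tensor products. Since $U_a$ is bounded and $H^a$ is asymptotically complete, $U_a(t)\phi_T$ is approximated as $t\to\infty$, to any precision, by finite sums of channel waves of $H$. By Lemma 4.1(iii), the same is true of $\vartheta(x/t)v(t)$. As $w$ is channel-free, $m(t)\to0$.

Integrating (6.6) over $[hL,\infty)$ and using (6.4), we obtain (6.3). ∎

**Theorem 6.2.** *Every channel-free solution is zero.*

*Proof.* Let $w$ be channel-free. Let $J$ be disjoint from $\mathcal T(H)\cup\sigma_{\rm b}(H)$, and let $f\in\mathcal F$. By Proposition 6.1, the values of $w_f$ form a non-incoming set.

Let $\phi$ have compact support, and take $R$ so large that $\theta_R\phi=\phi$. By (6.1) and (5.3), for large $s$,
$$(w_f(t),\phi)=\big(w_f(t-s),\theta_RU_{f_1}(s)\theta_R\phi\big)+O(R^{-\delta})+O(s^{-\infty}).$$
Let $s\to\infty$ along the sequence of Lemma 4.2(iii), and then let $R\to\infty$. We get $w_f=0$.

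Define the spectrum of $w$ as the support of the distribution $f\mapsto w_f(0)$, which is the Fourier transform of $w$ in time. We have shown that it is contained in $\mathcal T(H)\cup\sigma_{\rm b}(H)$. So it is closed and countable.

If $w\ne0$, the spectrum is not empty, and hence has an isolated point $\lambda$. Choose $f$ equal to $1$ near $\lambda$ and vanishing near the rest of the spectrum. Then $w_f$ is bounded and has spectrum $\{\lambda\}$. Therefore $w_f(t)=e^{-it\lambda}\psi$ with $\psi\ne0$, and $H\psi=\lambda\psi$.

Now $\Psi(t)=e^{-it\lambda}P_\lambda\bar\psi$ is a channel wave, and $(w_f(-t),\Psi(t))=\|\psi\|^2$. This is impossible, since $w_f$ is channel-free. ∎

### 6.2. Proof of Theorem 3.1

Suppose that $u$ does not scatter. On the bounded continuous functions $\Phi:[0,\infty)\to\mathcal H$, consider the seminorm $\limsup_{t\to\infty}\|\Phi(t)\|$. By the Hahn–Banach theorem there is a linear functional $\ell$, continuous for this seminorm, which vanishes on all channel waves and satisfies $\ell(U(\cdot)u)=1$.

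Define $w(-s)\in\mathcal H$, for $s\in\mathbb R$, by
$$(w(-s),\phi)=\ell\big(U(\cdot-s)\phi\big),\qquad\phi\in\mathcal H.$$
By stability, $w$ is bounded on $\mathbb R$. Since $U^T=U$, we have $w(t)=U(t)w(0)$. For a channel wave $\Psi$, Lemma 4.1(ii) gives
$$(w(-s),\Psi(s))=\ell\big(U(\cdot-s)\Psi(s)-\Psi(\cdot)\big)\to0,\qquad s\to+\infty.$$
So $w$ is channel-free, and $w=0$ by Theorem 6.2. This contradicts $(w(0),u)=1$. The theorem is proved, and the induction is complete. ∎

### 6.3. The wave operators: proof of Theorem 3.2

A finite sum of eigenvectors of $H^a$ with real eigenvalues is recurrent under $U^a(t)$ as $t\to+\infty$. Hence
$$M^{-1}\|v\|\le\|U_a(t)v\|\le M\|v\|,\qquad v\in\mathcal K_a,\quad t\in\mathbb R.$$

Suppose $X_a\not\subset X_b$, and apply Lemma 4.1(iii) with $\chi(y)=\theta(\pi^by/\eta)$. For $v_b\in\mathcal K_b$, the wave $U_b(t)v_b$ is asymptotically located in $\{|x^b|\le\eta|t|\}$. For $v_a\in\mathcal K_a$, the asymptotic mass of $U_a(\pm t)v_a$ in that region tends to $0$ with $\eta$. Thus waves with different indices decouple, and
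$$M^{-1}\|v\|\le\liminf_{t\to\pm\infty}\|\mathcal J(t)v\|\le\limsup_{t\to\pm\infty}\|\mathcal J(t)v\|\le M\|v\|,\tag{6.7}$$
$$\lim_{t\to+\infty}(\mathcal J(-t)v',\mathcal J(t)v)=\sum_a(v_a',v_a)=:(v',v)_{\mathcal K}.\tag{6.8}$$

By (E2), $\mathcal H_{\rm b}$ and $\mathcal H_{\rm s}$ are orthogonal for the bilinear form, and the same holds in each subsystem. So $\mathcal K_a$ is the range of a bounded symmetric projection. Consequently $(\cdot,\cdot)_{\mathcal K}$ identifies $\mathcal K$ with its dual.

By (6.7), the approximations in Definition 2.1 have the form $\mathcal J(t)v_n$ with $v_n$ a Cauchy sequence. This defines $\Omega$. The same inequalities give uniqueness, $\|\Omega\|\le M^2$, and the description of the kernel.

Lemma 4.1(ii) and density show that $W_-$ exists and that
$$U(t)W_-v-\mathcal J(t)v\to0,\qquad t\to-\infty.$$
So $W_-$ is injective by (6.7), and the vectors in its range have orbits bounded in the past. By (6.8), $(W_-v',u)=(v',\Omega u)_{\mathcal K}$. Hence $W_-$ is the transpose of $\Omega$, and $\Omega$ has dense range. This proves (i).

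Now let $w$ be a solution bounded for $t\le0$, and therefore on $\mathbb R$. By Lemma 4.1(ii), $\lim_{t\to+\infty}(w(-t),\mathcal J(t)v)$ exists and is a bounded functional of $v$. Write it as $(v',v)_{\mathcal K}$. By (6.8), $w(t)-U(t)W_-v'$ is channel-free. Theorem 6.2 gives $w(0)=W_-v'$, which proves (ii).

By (ii) and uniform boundedness, $W_-$ is surjective if and only if $\sup_{t\in\mathbb R}\|U(t)\|<\infty$. By Sz.-Nagy's theorem [SN], this is equivalent to similarity of $H$ to a self-adjoint operator. In that case $W_-$ and its transpose $\Omega$ are isomorphisms, and (i) gives $U(-t)\mathcal J(t)\Omega u\to u$. The intertwining relations follow from the definitions. ∎

### 6.4. Growing modes: proof of Theorem 3.4

Necessity again follows from uniform boundedness. For sufficiency, we first check that $\Pi$ has the form (4.1).

Let $\rho$ be smooth and bounded, with $|\nabla\rho|\le1$ and $|\Delta\rho|\le C$. On the contour defining $\Pi$, the operator $(e^{\beta\rho}He^{-\beta\rho}-H)(H-z)^{-1}$ has norm $O(\beta)$. So $e^{\beta\rho}\Pi e^{-\beta\rho}$ is bounded for small $\beta>0$, uniformly in $\rho$. Since $\Pi$ has finite rank, its range is $\Pi C_c^\infty(X)$. Letting $\rho$ increase to $\langle x\rangle$, we see that $e^{\beta\langle x\rangle}\psi\in L^2$ for every $\psi\in\operatorname{Ran}\Pi$. As $\Pi^T=\Pi$, (4.1) follows.

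For large $\gamma$, the operator $\tilde H=H-i\gamma\Pi$ is stable, because
$$e^{-it\tilde H}=U(t)(1-\Pi)+e^{-\gamma t}U(t)\Pi.$$
It has the same proper subsystems as $H$. Its eigenvectors with real eigenvalues lie in $\operatorname{Ker}\Pi$, where $\tilde H=H$. Theorem 3.1, which we proved with a term (4.1) allowed, applies to $\tilde H$ and gives the result. ∎

## Appendix A. Proof of Lemma 4.1

(i) We may assume $X_a\ne\{0\}$. Choose $z\in X_a\cap Y_a$ and conjugate $H$ by the translation through $nz$. This leaves $H_a$ unchanged, while the conjugates of $I_a$ are uniformly bounded and tend strongly to $0$. By the Dyson series, the conjugates of $U(t)$ tend strongly to $U_a(t)$. So $\|U_a(t)\|\le M$. Finally $U_a(t)$ is the tensor product of $U^a(t)$ with a unitary operator.

(ii) This is Hack's argument [Ha]. By density we may take $\varphi$ in the Schwartz space. By Duhamel's formula it suffices to show that $\|I_a\Psi(t)\|$ is integrable on $\mathbb R$.

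Let $b\not\le a$. Let $Z$ be the orthogonal complement of $X_a\cap X_b$ in $X_a$, and $k=\dim Z\ge3$. Choose $m$ with $k/(1+\delta)<m<k$; then $m>2$. Since $\pi^b$ is injective on $Z$,
$$\sup_{x^a}\big\|\langle\pi^b(x^a+\cdot)\rangle^{-1-\delta}\big\|_{L^m(Z)}<\infty.$$
Hölder's inequality and the free dispersive estimate in the variable $Z$ give
$$\|\langle x^b\rangle^{-1-\delta}\Psi(t)\|\le C|t|^{-k/m},\qquad k/m>1.$$
This controls $V_b\Psi(t)$. Taking $X_b=\{0\}$, it also controls $K\Psi(t)$.

(iii) For an eigenvector $\psi$, the variable $x^a/t$ tends to $0$ in probability in the state $e^{-it\lambda}\psi$. We may therefore replace $\chi(x/t)$ by $\chi(x_a/t)$. It remains to use that $e^{itp_a^2/2}\chi(x_a/t)e^{-itp_a^2/2}\to\chi(p_a)$ strongly. ∎

**Remark A.1.** Hypothesis 2 can be dropped if every eigenvector $\psi$ of a proper subsystem, with real eigenvalue, satisfies $\langle x^a\rangle^\kappa\psi\in L^2$ for some $\kappa>0$. In that case also $\langle x^a\rangle^\kappa\nabla\psi\in L^2$. Take $\hat\varphi\in C_c^\infty(X_a\cap Y_a)$ and $\eta>0$ small. The function $\theta(x^a/(\eta|t|))\Psi(t)$ is asymptotic to $\Psi(t)$ and solves (1.1) up to $O(|t|^{-1-\min(\kappa,\delta)})$, which gives (ii). For two particles this decay condition is automatic. We do not know whether it is needed for $N\ge3$ in dimensions one and two.
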